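\documentclass{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\N}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title{On the distribution of the number of nodal domains\\ of random spherical waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the number of nodal domains of a Gaussian random wave on the two-dimensional sphere is asymptotically normal whenever the number of eigenspaces in its frequency window diverges, however slowly. For a single eigenspace we describe all subsequential limit laws. Each is the sum of a non-degenerate Gaussian variable and an independent, possibly vanishing, quadratic form in the low modes of the squared eigenfunction. No percolation hypothesis is assumed.
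\end{abstract}

\begin{itemize}
\item \textbf{Keywords and Phrases:} Nodal Domains, Spherical Harmonics, Central Limit Theorem, Wiener Chaos, Wave Packets
\item \textbf{AMS Classification:} 60G60, 60F05, 60D05, 33C55
\end{itemize}

\section{Introduction}

\subsection{Statement of the main results}

This paper concerns the high-energy limit law of the number of nodal domains of Gaussian waves on $\mathcal S^2$. Let $f_j$, $j\ge1$, be independent random spherical harmonics, that is, centred Gaussian fields with covariance $P_j(x\cdot y)$, where $P_j$ is the Legendre polynomial. For integers $1\le\eta\le\ell$ set
\[
f=\sum_{j=\ell}^{\ell+\eta-1}\sqrt{c_j}\,f_j,\qquad c_j=\frac{2j+1}{\eta(2\ell+\eta)} .
\]
The case $\eta=1$ is the random spherical harmonic of degree $\ell$. The cases $1\ll\eta\ll\ell$ and $\eta\asymp\ell$ are the monochromatic and band-limited ensembles of \cite{SW}. Let $\N$ be the number of connected components of $\{f\neq0\}$. The letters $Z,Z_{jm}$ denote independent standard Gaussian variables.

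\begin{theorem}\label{T1}
If $\ell\to\infty$ and $\eta=\eta(\ell)\to\infty$, then
\begin{equation}\label{clt}
\frac{\N-\E\N}{\sqrt{\Var\N}}\longrightarrow Z\quad\text{in law}.
\end{equation}
\end{theorem}

For one eigenspace a second term may appear. Let $Y_{jm}$ be real orthonormal spherical harmonics. For even $j$ with $2\le j\le2\ell$, let $\zeta_{jm}$ be the centred variable $\int f_\ell^2\,Y_{jm}$, normalised to have variance one.

\begin{theorem}\label{T2}
Let $\eta=1$. The limits
\[
\lambda_j=\lim_{\ell\to\infty}\frac{\Cov(\N,\zeta_{jm}^2)}{2\ell},\qquad j=2,4,\dots,
\]
exist and do not depend on $m$. Consider any sequence of degrees along which $\ell^{-2}\Var\N\to v\in[0,\infty]$.
\begin{itemize}
\item[(i)] If $v=\infty$, then \eqref{clt} holds.
\item[(ii)] If $v<\infty$, then $\tau^2:=v-2\sum_j(2j+1)\lambda_j^2$ is strictly positive, and
\[
\frac{\N-\E\N}{\ell}\longrightarrow \tau Z+\sum_{j=2,4,\dots}\lambda_j\sum_{m=-j}^j(Z_{jm}^2-1)
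\]
in law, jointly with $\zeta_{jm}\to Z_{jm}$.
\end{itemize}
\end{theorem}

The limit in (ii) has a positive fourth cumulant unless every $\lambda_j$ vanishes. Hence:

\begin{corollary}\label{cor}
The number of nodal domains of $f_\ell$ satisfies \eqref{clt} if and only if $\ell^{-2}\Var\N\to\infty$ or all the $\lambda_j$ are zero.
\end{corollary}

We determine neither the order of $\Var\N$ nor the values of the $\lambda_j$. For $\eta=1$ we therefore do not decide which of (i) and (ii) occurs.

\subsection{On Berry cancellation}

Cammarota, Marinucci and Wigman \cite{CMW} showed that the number of critical values of $f_\ell$ in a generic interval has variance of order $\ell^3$, and that this term cancels for special intervals. For $\N$ the corresponding cancellation is the vanishing of the second Wiener chaos, which holds because $\N$ is invariant under rotations and independent of $\|f_\ell\|$; see \cite{GMPPS} for general results of this kind.

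Theorem \ref{T2} describes what remains. The quadratic form lies in the fourth chaos, as does the non-Gaussian limit of the toral nodal length \cite{MPRW}. The spherical nodal length and the total number of critical points both have an extra logarithm in the variance \cite{W,CW}. If $\N$ has one too, case (i) applies. On the other hand, the percolation model of Bogomolny and Schmit \cite{BS} predicts both a Gaussian limit and a variance proportional to $\ell^2$. By Corollary \ref{cor}, these predictions are compatible only if the whole sequence $(\lambda_j)$ vanishes.

\subsection{Overview of the proof}

We sort the nodal domains by their diameter $r$, measured in wavelengths. A disc of radius $r$ could a priori contain about $r$ domains of that size. Symmetry and Gaussian concentration reduce this to $r^{1-\gamma}$. The gain is too small to make large domains negligible, so the problem does not reduce to a local functional.

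Instead we split $f$ into independent pieces, each made of Gaussian beams along great circles whose poles lie in a small cap. We prove two estimates in $L^p$. First, the interaction of two separated caps comes almost entirely from small domains, where the fourth moment theorem applies. Second, the contribution of one cap is small compared with the true, unknown, standard deviation. Large domains thus contribute a sum of small independent terms, which is Gaussian whatever its variance may be.

To normalise these estimates we need an auxiliary lower bound on the variance. It is obtained by testing $\N$ against the critical values of low-lying saddles.

\subsection{Background and motivation}

\subsubsection{Nodal domains}

The distribution of the nodal count was proposed as a signature of quantum chaos in \cite{BGS} and modelled in \cite{BS}; that model is one of the motivations of \cite{CMW}. Nazarov and Sodin proved the law of large numbers \cite{NS1,NS2}, and that the variance grows at least like a small power of $\ell$ \cite{NS3}. Variance bounds for planar component counts are in \cite{BMM1,BMM3}.

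Central limit theorems for component counts were proved by Beliaev, McAuley and Muirhead \cite{BMM2} under fast decay of correlations, and by McAuley \cite{M} for integrable covariances. The discrete Gaussian free field is treated in \cite{MM}. The local limits of our fields have oscillating covariances that decay like $d^{-1/2}$, or $d^{-3/2}$ when $\eta\asymp\ell$, so none of these results applies. We know of no earlier limit law for the fluctuations of their nodal counts.

\subsubsection{Sources of the methods}

The use of stability together with concentration comes from \cite{NS1}, and the use of low-lying saddles from \cite{BS,NS3}. Proposition \ref{long} is related to the tortuosity of nodal lines, studied by other means in \cite{V}. The broad and narrow terms of Section \ref{S3} are modelled on Fourier restriction theory \cite{BG}. White noise on the space of lines appears in the study of second-chaos fluctuations in \cite{GPS}. Lemma \ref{query} is inspired by the revealment inequality of Schramm and Steif \cite{SS}. Weighting a cluster by its inverse size goes back at least to \cite{AKN}.

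\subsection{Plan of the paper}

Section \ref{S2} decomposes $\N$ by scale, and Section \ref{S3} by direction. Section \ref{S4} proves the two theorems. Section \ref{S5} proves the auxiliary lower bound. The appendices contain the local and kernel estimates.

\section{Decomposition of the nodal count by scale}\label{S2}

\subsection{Notation and auxiliary results}

Throughout, $\ell$ is large and either $\eta=1$ or $\eta\to\infty$. We fix
\[
\gamma=1/200,\qquad \eps=\gamma/50,\qquad p=16/\gamma .
\]
Implicit constants never depend on $\ell$ or $\eta$. We work on the sphere of radius $\ell$, with geodesic balls $B(x,r)$, and write $\hat x=x/\ell$. The quantity $D(x,y)=\ell|\hat x\times\hat y|$ is comparable to the distance from $y$ to $\{x,-x\}$.

Let $H$ be the sum of the eigenspaces $H_j$, $\ell\le j<\ell+\eta$, normed so that $f$ is its standard Gaussian vector. Then $h(x)=\langle h,\kappa_x\rangle$ for unit vectors $\kappa_x$. Bernstein's inequality $|P_j(\cos\alpha)|\le(j\sin\alpha)^{-1/2}$ \cite{Sz} gives
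\begin{equation}\label{K}
K(x,y):=\langle\kappa_x,\kappa_y\rangle,\qquad |K(x,y)|\lesssim(1+D(x,y))^{-1/2}.
\end{equation}
We write $U^{[q]}=I_q(u_q)$ for the $q$th chaos component of a functional $U$. Here $u_q\in H^{\otimes q}$ is symmetric and $\|U^{[q]}\|_2^2=q!\|u_q\|^2$. Hypercontractivity states that $\|U^{[q]}\|_p\le(p-1)^{q/2}\|U^{[q]}\|_2$. In particular each chaos projection is bounded on $L^p$ \cite{NP}.

A point is \emph{$\delta$-unstable} for a function $u$ if $|u|+|\nabla u|\le\delta$ there. We use the usual isotopy principle: if zero is a regular value along a smooth family $u_s$, then the nodal sets are carried by an ambient isotopy of speed $O(|\partial_su_s|/|\nabla u_s|)$.

Let $\nu(x)$ be the number of components of $\{f\ne0\}\cap B(x,4)$ that meet $B(x,2)$. Let $P_{x,r}$ be the orthogonal projection of $H$ onto the angular modes $|m|\le31r$ about the axis through $x$. The next two lemmas are proved in Appendix \ref{AppA}.

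\begin{lemma}\label{local}
\begin{itemize}
\item[(a)] The norm $\|f\|_{C^2(B(x,4))}$ has Gaussian tails. The $C^1(B(x,4))$ distance from $f$ to its Taylor polynomial of degree $d$, in normal coordinates, has mean $O(e^{-d})$.
\item[(b)] For $\delta\le1/2$, the ball $B(x,4)$ contains a $\delta$-unstable point of $f$ with probability $O(\delta\log(1/\delta))$.
\item[(c)] $\PP(\nu(x)>s)\lesssim e^{-c\sqrt s}$.
\item[(d)] For $h\in H$ and $\delta\le1$, the set $\{|h|+|\nabla h|>\delta\|h\|\}$ is covered by $O(\delta^{-16})$ unit balls.
\end{itemize}
\end{lemma}

\begin{lemma}\label{modes}
For $z\in B(x,10r)$ we have $\|(I-P_{x,r})\kappa_z\|^2\lesssim e^{-r}$. For all $z$ we have $\|P_{x,r}\kappa_z\|^2\lesssim(r/D(x,z))^{1/2}$.
\end{lemma}

\subsection{Long nodal domains}

\begin{proposition}\label{long}
For $1\le s\le\ell/1000$, let $Y$ be the number of nodal domains of diameter at least $100s$ that meet $B(x,s)$. Then $\PP(Y>s^{1-\gamma})\lesssim_A s^{-A}$ for every $A$.
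\end{proposition}

\begin{proof}
Call an event \emph{overwhelming} if it fails with probability smaller than every power of $1/s$. We use the following consequence of Gaussian isoperimetry: if $\PP(f\in E)\ge s^{-C}$, then overwhelmingly $f=f'+h$ with $f'\in E$ and $\|h\|\le\log s$.

Put $\delta=s^{-1/40}$. By Lemma \ref{local}(d), for any such $h$,
\begin{equation}\label{bigh}
\{|h|+|\nabla h|>\delta/2\}\ \text{ is covered by $O(s^{1/2})$ unit balls}.
\end{equation}
Let $\mathcal U(u)$ be the $3$-neighbourhood of the set of $2\delta$-unstable points of $u$. By Lemma \ref{local}(b), the analogous set for $3\delta$ has area $O(s^2\delta\log s)$ in $B(x,3s)$ with probability at least $1/2$. Isoperimetry and \eqref{bigh} then show that, overwhelmingly, $|\mathcal U(f)\cap B(x,3s)|\le s^2\delta^{1/2}$. By Lemma \ref{local}(c), overwhelmingly every unit ball in $B(x,10s)$ meets at most $\log^3s$ nodal domains.

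Suppose that $s$ is large and $\PP(Y>s^{1-\gamma})\ge s^{-A}$. Define the \emph{cost} of a path for $u$ as the area of the part of $\mathcal U(u)$ within distance $1$ of the path. Each domain counted by $Y$ contains a path from some $y\in B(x,s)$ to $\partial B(y,s)$, inside $B(y,s)$. Overwhelmingly their costs for $f$ sum to at most $s^2\delta^{1/2}\log^3s$. So if $Y>s^{1-\gamma}$, one of them costs at most
\[
n=s^{1+\gamma-1/80}\log^3s .
\]
For $y,y'$ at distance $s$, let $E(y,y')$ be the set of $u\in H$ that are positive on some path of cost at most $n$ from $B(y,1)$ to $B(y',1)$ inside $B(y,s+2)$. By the pigeonhole principle and sign symmetry, $\PP(f\in E(y,y'))\ge s^{-A-5}$ for one such pair. By isotropy the same holds for all such pairs.

Let $y_1,\dots,y_{40}$ be a regular polygon of side $s$ centred at $x$. Overwhelmingly, for each $i$ we have $f=u_i+h_i$ with $u_i\in E(y_i,y_{i+1})$ and $\|h_i\|\le\log s$. Join the corresponding paths $\Gamma_i$ by segments of length at most $2$. The resulting closed curve separates $B(x,2s)$ from the complement of $B(x,9s)$.

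Let $\Omega$ be a negative domain counted by $Y$. Take a path in $\Omega$ from $B(x,s)$ to the complement of $B(x,40s)$, and move it for unit time along the field $-\nabla f/\max(|\nabla f|,\delta/2)$. It stays in $\Omega$ and moves by at most $1$, so it meets the closed curve at some point $z$.

Suppose that $z\in\Gamma_i$, and that $B(z,1)$ contains neither a $2\delta$-unstable point of $u_i$ nor a point of the set \eqref{bigh} for $h_i$. Then $f$ has no $\delta$-unstable point in $B(z,1)$. Along the trajectory ending at $z$, it therefore decreases at rate at least $\delta/2$ while $f>-\delta/2$. Hence $f(z)\le-\delta/2$ and $u_i(z)\le0$, which is impossible.

The cost bound and \eqref{bigh} thus confine $z$ to $O(n+s^{1/2})$ unit balls. Positive domains are treated in the same way. So overwhelmingly $Y\lesssim(n+s^{1/2})\log^3s=o(s^{1-\gamma})$, a contradiction.
\end{proof}

\subsection{Smooth local approximations}

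Let $r$ run over the powers of two in $[1,2\pi\ell)$. Let $\chi_r$ be a Lipschitz partition of unity on $[0,\pi\ell]$, with $\chi_r$ supported in $[r/2,2r]$ and $\chi_1$ in $[0,2]$. For a set $\Omega$ of diameter at most $2r$, let $w_r(\cdot,\Omega)$ be the probability density proportional to $(4r-\sup_{y\in\Omega}d(\cdot,y))_+$. It is $O(r^{-2})$, and it is Lipschitz in $\Omega$ for the Hausdorff distance. Summing over nodal domains, put
\[
\Phi_{r,x}=\sum_\Omega\chi_r(\diam\Omega)\,w_r(x,\Omega),\qquad\text{so that}\qquad\N=\sum_r\int\Phi_{r,x}\,dx .
\]
By Proposition \ref{long} and Lemma \ref{local}(c), $\|\Phi_{r,x}\|_p\lesssim r^{-1-\gamma}$.

In what follows $x$ ranges over oriented orthonormal frames, with invariant measure of total mass $4\pi\ell^2$. The same letter denotes the base point.

\begin{proposition}\label{dec}
There are a constant $A$ and even functionals $\Psi_{r,x}$, covariant under rotations, such that
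\begin{equation}\label{Psi}
\|\Psi_{r,x}\|_p\lesssim r^{-1-\gamma},\qquad\Big\|\sum_{r\le s}(\Psi_{r,x}-\Phi_{r,x})\Big\|_p\lesssim s^{-3}.
\end{equation}
Moreover $\Psi_{r,x}=\psi(\langle f,h_1\rangle,\dots,\langle f,h_n\rangle)$, where:
\begin{itemize}
\item each $h_i$ lies in the range of $P_{x,r}$, and equals $\int\kappa_z\,d\mu_i(z)$ for a measure of total variation at most $1$ on $B(x,10r)$;
\item $\sum_{i_1,\dots,i_q}\|\partial_{i_1}\cdots\partial_{i_q}\psi\|_\infty\lesssim_q r^{Aq}$ for every $q\ge1$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\Phi=\min(s^3,\sum_{r\le s}\Phi_{r,x})$, and let $b$ be a large constant. Let $\mathcal O$ be the vector of values of $P_{x,s}f$ on an $s^{-b}$-net of $B(x,10s)$, each with an added independent Gaussian error of standard deviation $s^{-b}$. Set $G_s=\E[\E[\Phi|\mathcal O]\,|f]$.

As a function of the values on the net, $G_s$ is a Gaussian mollification of a function bounded by $s^3$. This gives the derivative bounds. Also $P_{x,s}\kappa_z$ is the integral of the rotates of $\kappa_z$ about $x$ against a Dirichlet kernel. After rescaling, this gives the form of the $h_i$.

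Let $f'$ be a copy of $f$, conditionally independent of it given $\mathcal O$. Then $\|G_s-\Phi\|_p\le\|\Phi(f')-\Phi(f)\|_p$. By Lemmas \ref{local} and \ref{modes}, the following hold on $B(x,10s)$ outside an event of probability $O(s^{3-b/8})$: both functions have $C^2$ norm at most $s$; neither has an $s^{-b/8}$-unstable point; each has at most $s^3$ nodal domains; and $|f-f'|\lesssim s^{1-b}$. By interpolation $|\nabla(f-f')|\lesssim s^{1-b/2}$. The isotopy principle matches the domains up to Hausdorff distance $s^{-b/2}$. Hence $\|G_s-\sum_{r\le s}\Phi_{r,x}\|_p\lesssim s^{-3}$ for large $b$. Take $\Psi_{s,x}=G_s-G_{s/2}$, with $G_{1/2}=0$.
\end{proof}

Define
\[
X_r=\int(\Psi_{r,x}-\E\Psi_{r,x})\,dx,\qquad X=\sum_rX_r,\qquad\sigma=\|X\|_2 .
\]
These functionals are even and invariant under rotations, and $\|\N-\E\N-X\|_p=O(1/\ell)$. It therefore suffices to study $X$. The following bound is proved in Section \ref{S5}.

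\begin{proposition}\label{low}
We have $\|\sum_{q\ge6}X^{[q]}\|_2\gtrsim\ell$. In particular $\sigma\gtrsim\ell$.
\end{proposition}

\subsection{Chaos estimates at one scale}

Write $X_r^{[q]}=I_q(\mathbf k_{r,q})$. The \emph{flattenings} of a tensor in $H^{\otimes q}$ are the operators $H^{\otimes k}\to H^{\otimes(q-k)}$, $0<k<q$, that it defines.

\begin{lemma}\label{chaos}
\begin{itemize}
\item[(a)] Let $0\le T\le I$ and $\vartheta=\sup_x\|P_{x,r}TP_{x,r}\|$. Uniformly in $q\ge6$,
\[
q!\,\|(T^{1/2})^{\otimes q}\mathbf k_{r,q}\|^2\lesssim q^{-6}\vartheta^{q-6}r^C\ell^2 .
\]
\item[(b)] For fixed $r$ and $q\ge6$, the flattenings of $\mathbf k_{r,q}$ have operator norm $o(\ell)$. If $\eta\to\infty$, this also holds for $q=4$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $K^*(x,y)$ be the supremum of $|K|$ over $B(x,10r)\times B(y,10r)$, and let $\Lambda_k=\int K^*(x,y)^k\,dy$. By \eqref{K}, $\Lambda_6\lesssim r^2$. For fixed $r$ we have $\Lambda_k\lesssim\ell^{2-k/2}$ if $k\le3$, and $\Lambda_k\lesssim\log\ell$ if $k\ge4$.

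(a) Taking the chaos of order $q-6$ of the sixth derivative of $X_r$ gives
\[
\frac{q!}{(q-6)!}\mathbf k_{r,q}=\int\sum_{i}h_{i_1}\otimes\dots\otimes h_{i_6}\otimes\beta_{i,x}\,dx .
\]
Here $\beta_{i,x}$ lies in the range of $P_{x,r}^{\otimes(q-6)}$, and $\sqrt{(q-6)!}\sum_i\|\beta_{i,x}\|\lesssim r^{6A}$. Apply $T^{1/2}$ to the last $q-6$ factors. The squared norm of the result is $\lesssim\vartheta^{q-6}r^{12A}\ell^2\Lambda_6/(q-6)!$. Applying $T^{1/2}$ to the other factors can only decrease it.

(b) The tensor $\mathbf k_{r,q}$ is a bounded combination of tensors $\int h_{i_1}\otimes\dots\otimes h_{i_q}\,dx$. By Cauchy--Schwarz and Schur's test, its $k$th flattening has norm $\lesssim(\Lambda_k\Lambda_{q-k})^{1/2}$. This is $o(\ell)$ for $q\ge6$.

Now let $q=4$. For $k=1,3$, rotation invariance gives each singular value multiplicity at least $2\ell+1$. The norm is therefore at most $\ell^{-1/2}\|\mathbf k_{r,4}\|\lesssim(\ell\log\ell)^{1/2}$. For $k=2$ we use Laplace's formula \cite{Sz}
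\[
P_j(\cos\alpha)=\big(\tfrac2{\pi j\sin\alpha}\big)^{1/2}\cos\big((j+\tfrac12)\alpha-\tfrac\pi4\big)+O(j^{-3/2}),
\]
which is uniform on compact subsets of $(0,\pi)$. If $\eta\to\infty$, summation by parts in $j$ gives $K=o(\ell^{-1/2})$ at such angles. With \eqref{K}, this yields $\Lambda_2=o(\ell)$.
\end{proof}

\section{Decomposition by direction}\label{S3}

\subsection{Independent families of Gaussian beams}

We identify a great circle with its pole $\pm n$ in the projective plane. That plane carries the metric $|n\times n'|$ and the uniform probability measure $dn$. Balls in this metric are called \emph{caps}. The great circle through $x$ and $y$ has pole $n(x,y)$.

Given an orthonormal basis $(e_1,e_2,n)$, let $\Pi^j_n$ be the projection of the complexified $H_j$ onto the beam $(\hat x\cdot(e_1+ie_2))^j$. For an even function $\varphi(n)$ with $0\le\varphi\le1$, put
\[
T_\varphi=\bigoplus_j(2j+1)\int\varphi(n)\Pi^j_n\,dn,\qquad K_\varphi(x,y)=\langle\kappa_x,T_\varphi\kappa_y\rangle ,
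\]
the integral being over both signs of $n$. The operator $T_\varphi$ is real and non-negative, and $T_1=I$ by Schur's lemma. Call $\varphi$ \emph{$\theta$-smooth} if $|\nabla^k\varphi|\lesssim_k\theta^{-k}$ for all $k$. The next lemma is proved in Appendix \ref{AppB}.

\begin{lemma}\label{kernel}
\begin{itemize}
\item[(a)] Suppose $\varphi$ is $\theta$-smooth and its support is at distance at least $\beta\ge\theta$ from $n(x,y)$. Then $|K_\varphi(x,y)|\lesssim_k(\theta\beta D(x,y))^{-k}$ for every $k$.
\item[(b)] Suppose $\varphi$ is supported in a cap of radius $\theta$ about $n_*$. Then
\[
\|T_\varphi\|\lesssim\ell\theta^2,\qquad K_\varphi(x,x)\lesssim\min\big(\theta,\sqrt\ell\,e^{-\ell(|\hat x\cdot n_*|-2\theta)_+^2}\big).
\]
If moreover $31r\le\ell/4$, then $\|P_{x,r}T_\varphi P_{x,r}\|\lesssim r\theta$.
\end{itemize}
\end{lemma}

For a finite partition of unity $(\varphi_a)$ we may write $f=\sum_aT_{\varphi_a}^{1/2}\xi_a$, with independent standard Gaussian vectors $\xi_a$. Let $\E_S$ be the conditional expectation given $(\xi_a)_{a\in S}$, and let $\Delta_a=I-\E_{\{a\}^c}$. The law of $\E_SU$ depends only on $\varphi=\sum_{a\in S}\varphi_a$. It is the law of the functional $U^\varphi$ with chaos kernels $(T_\varphi^{1/2})^{\otimes q}u_q$.

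If $U$ is centred and invariant under rotations, then
\begin{equation}\label{share}
\|U^\varphi\|_2^2\le\|U\|_2^2\int\varphi\,dn .
\end{equation}
Indeed, $T_\varphi^{\otimes q}\le T_\varphi\otimes I$. The partial trace of $u_qu_q^*$ over $q-1$ factors commutes with rotations, so it is scalar on each $H_j$. Finally, the normalised trace of $T_\varphi$ on $H_j$ is $\int\varphi$.

The \emph{standard partition at scale $\theta$} is a $\theta$-smooth partition of unity subordinate to the caps of radius $\theta$ about a maximal $\theta/2$-separated set $\{n_a\}$. Order its indices, and call $a,b$ \emph{far} if $|n_a\times n_b|>20\theta$.

A centred $U$ has the orthogonal Hoeffding decomposition $U=\sum_{S\ne\emptyset}U_S$, where $U_S=\E_S\prod_{a\in S}\Delta_aU$. Call $S$ \emph{narrow} if none of its elements is far from $\min S$. Let $Z_a$ be the sum of the $U_S$ over narrow $S$ with $\min S=a$. Sort the other sets by $a=\min S$ and by their first element $b$ far from $a$. This gives
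\begin{equation}\label{bn}
U=\sum_aZ_a+U^{\rm br},\qquad U^{\rm br}=\sum_{a<b\ \rm far}\E_{S(a,b)}\Delta_a\Delta_bU,
\end{equation}
where $S(a,b)$ consists of the indices $\ge a$, except those that are far from $a$ and smaller than $b$.

Each $Z_a$ is a signed sum of boundedly many $\E_SU$, with no element of $S$ far from $a$. Thus the $Z_a$ split into boundedly many independent families. If at most $n$ of them are non-zero, Rosenthal's inequality gives
\begin{equation}\label{ros}
\Big\|\sum_aZ_a\Big\|_p\lesssim\|U\|_2+n^{1/p}\max_a\|Z_a\|_p .
\end{equation}

\subsection{Statement of the principal estimates}

\begin{proposition}[Two caps]\label{two}
Let $\theta\ge\ell^{-1/2-2\eps}$. Let $\varphi_a,\varphi_b$ be $\theta$-smooth members of a partition of unity, supported in caps of radius $\theta$ whose centres satisfy $|n_a\times n_b|>20\theta$. Then
\[
\|\Delta_a\Delta_bX_r\|_p\lesssim\ell\,r^{-\gamma}(r/\theta)^{5\eps}\Big(1+\frac1{r\theta}\Big).
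\]
\end{proposition}

Let $Q$ be a sufficiently large constant. A prime on $X$ or $X_r$ denotes the projection onto the chaoses of order greater than $Q$.

\begin{proposition}[One cap]\label{one}
Fix a sufficiently small $\theta$. Let $\varphi$ be a sum of members of the standard partition at scale $\theta$, none of them far from a given index. Then $\|(X')^\varphi\|_p\le\sigma\theta^{\gamma/4}$ for large $\ell$.
\end{proposition}

\subsection{Proof of Proposition \ref{two}}

Realise $\xi_a,\xi_b$ as the values at time $1$ of independent Brownian motions $W^a,W^b$ in $H$. For a smooth functional $F$, let $u[F](s,t)$ be the conditional expectation of $\nabla_{\xi_a}\nabla_{\xi_b}F$ given $W^a_s$, $W^b_t$ and the other $\xi_c$. By the Clark--Ocone formula, $\Delta_a\Delta_bF$ is the double It\^o integral of $u[F]$.

Apply the two-sided Burkholder--Davis--Gundy inequality first in $W^a$. Then apply it in $W^b$ to the resulting $L^2([0,1];H)$-valued integrand. We obtain
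\begin{equation}\label{bdg}
\|\Delta_a\Delta_bF\|_p\asymp\big\|\,|u[F]|\,\big\|_p ,
\end{equation}
where $|\cdot|$ is the norm of $L^2([0,1]^2;H\otimes H)$ and the constants depend only on $p$.

Put $u_x=u[\Psi_{r,x}]$, so that $|u[X_r]|^2=\iint\langle u_x,u_y\rangle\,dx\,dy$. From \eqref{bdg} and Proposition \ref{dec} we get two bounds:
\begin{equation}\label{twob}
\|\langle u_x,u_y\rangle\|_{p/2}\lesssim r^{-2-2\gamma},\qquad
|\langle u_x,u_y\rangle|\lesssim r^{4A}\sup|K_{\varphi_a}|\,\sup|K_{\varphi_b}| .
\end{equation}
The suprema are over $B(x,10r)\times B(y,10r)$. We show that the second bound is very small for most pairs $(x,y)$.

For $i=a,b$ let
\[
\omega_i(x,y)=\ell\,|(\hat x\times\hat y)\times n_i|=D(x,y)\,|n(x,y)\times n_i|,\qquad\omega=\max(\omega_a,\omega_b).
\]
These functions and $D$ are $1$-Lipschitz in each variable, and $\omega\ge10\theta D$. Suppose $\omega(x,y)=\omega_i(x,y)\ge100r$. Then on the product of the two balls $\omega_i\ge\frac45\omega(x,y)$ and $\omega_i\ge4\theta D$. Lemma \ref{kernel}(a), with $\beta=\omega_i/(2D)$, gives $\sup|K_{\varphi_i}|\lesssim_k(\theta\omega(x,y))^{-k}$.

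If $\omega(x,y)\le t$, then $D\le t/\theta$ and the direction of $y$ seen from $x$ lies in a set of angles of measure $O(t/D)$. In polar coordinates the area element is $D$ times length times angle. So
\begin{equation}\label{area}
|\{y:\omega(x,y)\le t\}|\lesssim t\min(\ell,t/\theta).
\end{equation}
Let $R=100(r/\theta)^\eps(r+1/\theta)$. Since $\theta R\ge(r/\theta)^\eps$, taking $k$ large shows that the pairs with $\omega>R$ contribute $O(\ell^2r^{-2})$ to $|u[X_r]|^2$.

By Lemma \ref{kernel}(b), the same holds for the pairs with $|\hat x\cdot n_a|>2\theta+10r/\ell+\ell^{\eps-1/2}$. Our assumption on $\theta$ gives $\ell^{\eps-1/2}\le\theta^{1-7\eps}$. By \eqref{area}, the remaining pairs have measure
\[
\lesssim(\ell^2\theta^{1-7\eps}+\ell r)\,R\min(\ell,R/\theta)\lesssim\ell^2R^2\theta^{-7\eps}.
\]
On these pairs we use the first bound in \eqref{twob}. Then \eqref{bdg} gives $\|\Delta_a\Delta_bX_r\|_p\lesssim\ell R\,\theta^{-4\eps}r^{-1-\gamma}$, as required.\qed

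\subsection{Proof of Proposition \ref{one}}

Let $\theta_i=\theta^{(1+\eps)^i}$. Let $\mathcal F_i$ be the set of products $\varphi^{(0)}\cdots\varphi^{(i)}$, where $\varphi^{(k)}$ is as in the statement at scale $\theta_k$. Since $\sum_{k\le i}1/\theta_k\le2/\theta_i$, these products are $\theta_i$-smooth uniformly in $i$. Put
\[
m_i=\sup_{\varphi\in\mathcal F_i}\|(X')^\varphi\|_p .
\]
We prove $m_i\le\sigma\theta_i^{\gamma/4}$ by downward induction.

At the first $i$ with $\theta_i<\ell^{-1/2-\eps}$, Lemma \ref{kernel}(b) gives $\|T_\varphi\|\lesssim\ell^{-2\eps}$. By hypercontractivity, $m_i\le\sigma\sum_{q>Q}(Cp\,\ell^{-2\eps})^{q/2}\le\sigma/\ell$. This starts the induction.

For smaller $i$, take $\varphi\in\mathcal F_i$ and multiply it by the standard partition at scale $\theta_{i+1}$. This splits it into $n\lesssim\theta_i^{-2\eps}$ pieces. Apply \eqref{bn} to $U=(X')^\varphi$ and these pieces. By \eqref{share} and \eqref{ros}, the narrow part has $L^p$ norm
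\[
\lesssim\sigma\theta_i+\theta_i^{-2\eps/p}m_{i+1}.
\]
The broad part has $O(\theta_i^{-4\eps})$ terms, which we bound scale by scale.

If $r\ge\theta_i^{\eps-1}$, then $1/\theta_{i+1}\le r^{1+3\eps}$. Proposition \ref{two} bounds the contribution of $X_r'$ to each term by $O(\ell r^{-\gamma+14\eps})$.

If $r<\theta_i^{\eps-1}$, then $\|P_{x,r}T_\varphi P_{x,r}\|\lesssim\theta_i^\eps$. For large $Q$, Lemma \ref{chaos}(a) and hypercontractivity bound that contribution by
\[
4\|(X_r')^\varphi\|_p\lesssim\ell r^C\sum_{q>Q}p^{q/2}(C\theta_i^\eps)^{(q-6)/2}\lesssim\ell\theta_i .
\]

Summing over $r$ and over the terms, the broad part is $O(\ell\theta_i^{\gamma/2})$. Since $\ell\lesssim\sigma$ and $2/p=\gamma/8$, the induction hypothesis gives
\[
m_i\le C\sigma\theta_i^{\gamma/2}+C\theta_i^{-\eps\gamma/8}m_{i+1}\le C\sigma\theta_i^{\gamma/4}\big(\theta_i^{\gamma/4}+\theta_i^{\eps\gamma/8}\big).
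\]
This is at most $\sigma\theta_i^{\gamma/4}$ when $\theta$ is small.\qed

\section{Asymptotic distribution of the nodal count}\label{S4}

\subsection{A criterion for asymptotic normality}

Call a sequence of functionals \emph{elementary} if it lies in a fixed finite sum of chaoses of order at least two, has $L^2$ norm $O(\sigma)$, and all flattenings of its kernels have operator norm $o(\sigma)$.

The norm of a contraction $u\otimes_ku$ is at most $\|u\|$ times the norm of the corresponding flattening. So the fourth moment theorems of Nualart--Peccati and Peccati--Tudor \cite[Theorems 5.2.7 and 6.2.3]{NP} apply. They say that finitely many elementary sequences, divided by $\sigma$, converge to a Gaussian vector along any subsequence on which their covariances converge. All moments converge as well.

Call a sequence \emph{nearly elementary} if, for every $\delta>0$, it is eventually within $\delta\sigma$ in $L^2$ of an elementary one. Such sequences are also jointly asymptotically Gaussian. Both classes are stable under sums and under the operators $\E_S$.

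\begin{proposition}\label{crit}
Suppose $U-X$ lies in the second and fourth chaoses, and $\|U^\varphi\|_2^2\lesssim\sigma^2\int\varphi$ for all $\varphi$. Suppose also that either $U^{[2]}+U^{[4]}$ is elementary, or $\eta\to\infty$ and $U=X$. Then, for each real $s$,
\[
\E e^{isU/\sigma}-\exp\big(-s^2\|U\|_2^2/2\sigma^2\big)\longrightarrow0 .
\]
\end{proposition}

\begin{proof}
Fix a large integer $M$, and then a small $\theta$ with $\theta^{\gamma/8}\le M^{-1/2}$. Use \eqref{bn} for the standard partition at scale $\theta$.

\emph{The broad part is nearly elementary.} By Proposition \ref{two}, the scales $r>r_0$ contribute $O_\theta(\ell r_0^{-\gamma/2})$ to $X^{\rm br}$ in $L^2$. For $r\le r_0$, Lemma \ref{chaos}(a) with $T=I$ shows that the chaoses above $q_0$ contribute $O_{r_0,\theta}(\ell q_0^{-2})$. The remaining terms $X_r^{[q]}$ are elementary by Lemma \ref{chaos}(b) if $q\ge6$, or if $q=4$ and $\eta\to\infty$. Finally $X^{[2]}$ is elementary, since its kernel is invariant and so has eigenvalues of multiplicity at least $2\ell+1$. As $\sigma\gtrsim\ell$, the claim follows under either hypothesis.

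\emph{Grouping the caps.} Fix a unit vector $e$. Divide the indices into zones $J_1,\dots,J_M$, according to which of $M$ equal subintervals of $[0,1]$ contains $|n_a\cdot e|$. Write $\E_i,\E_{>i},\E_{\ge i}$ for conditioning on the corresponding zones, and set
\[
U_i=\E_iU,\qquad Y_i=(\E_{\ge i}-\E_i-\E_{>i})U^{\rm br}.
\]
Then $U-\sum_i(U_i+Y_i)$ is the sum of the $U_S$ over the narrow $S$ that meet two zones. All the caps involved lie within $O(\theta)$ of the zone boundaries, in a set of measure $O(M\theta)$. Hence
\begin{equation}\label{zones}
\Big\|U-\sum_i(U_i+Y_i)\Big\|_2^2\lesssim M\theta\sigma^2\le\sigma^2/M .
\end{equation}
The $U_i$ and $Y_i$ are mutually orthogonal.

\emph{Factorisation.} Write $Y_i=Y_i(\alpha,\beta)$, where $\alpha$ is the noise in zone $i$ and $\beta$ is the noise in the later zones. Let $F=e^{isY_i/\sigma}-\E e^{isY_i/\sigma}$, and let $\alpha',\beta'$ be independent copies. If $|G_1|,|G_2|\le1$, two applications of Cauchy--Schwarz give the box-norm inequality
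\[
|\E F(\alpha,\beta)G_1(\alpha)G_2(\beta)|^4\le\E\,F(\alpha,\beta)\overline{F(\alpha',\beta)}\,\overline{F(\alpha,\beta')}F(\alpha',\beta').
\]
The conditional mean of $Y_i$ given either argument is zero, so its four copies are uncorrelated. They are nearly elementary, hence asymptotically independent, and the right side tends to zero. Using this for $i=1,2,\dots$ in turn,
\[
\E e^{is\sum_i(U_i+Y_i)/\sigma}=\prod_i\E e^{isU_i/\sigma}\,\prod_ie^{-s^2\|Y_i\|_2^2/2\sigma^2}+o(1).
\]

\emph{Each zone is small.} We have $\|U_i\|_2\lesssim\sigma M^{-1/2}$. Proposition \ref{one}, together with hypercontractivity for the chaoses of order at most $Q$, gives $\|Z_a\|_p\lesssim\sigma\theta^{\gamma/4}$. By \eqref{ros} applied to $U_i$,
\[
\Big\|\E_i\sum_aZ_a\Big\|_p\lesssim\sigma M^{-1/2}+\sigma\theta^{\gamma/4-2/p}\lesssim\sigma M^{-1/2}.
\]
The other part of $U_i$ is $\E_iU^{\rm br}$. Up to an arbitrarily small multiple of $\sigma$ in $L^2$, it is elementary, and the approximant eventually has $L^4$ norm $O(\sigma M^{-1/2})$. Taylor's formula now gives
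\[
\E e^{isU_i/\sigma}=1-s^2\|U_i\|_2^2/2\sigma^2+O(M^{-3/2})+o(1).
\]
With \eqref{zones}, the difference in the statement is $O(M^{-1/2})+o(1)$. Let $\ell\to\infty$ and then $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Apply Proposition \ref{crit} with $U=X$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

\subsubsection{The fourth chaos}

Let $\eta=1$. Under rotations, the symmetric square of $H$ is the sum of one copy of $H_j$ for each even $j\le2\ell$. The $j$th summand has an orthonormal basis $u_{jm}$ with $\zeta_{jm}=I_2(u_{jm})/\sqrt2$ for $j\ge2$.

View the $u_{jm}$ as operators on $H$. The sum $\sum_mu_{jm}^2$ is invariant, so it equals $\frac{2j+1}{2\ell+1}I$. This and the product formula give
\begin{equation}\label{uop}
\|u_{jm}\|_{\rm op}^2\lesssim_j1/\ell,\qquad\|I_4(u_{jm}\otimes u_{jm})-2(\zeta_{jm}^2-1)\|_2\lesssim_j\ell^{-1/2}.
\end{equation}
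The difference in the second estimate lies in the second chaos.

Write $X^{[4]}=I_4(\mathbf k_4)$. The middle flattening of $\mathbf k_4$ commutes with rotations, so it acts on the $j$th summand as a scalar $e_j$. Thus
\begin{equation}\label{ej}
24e_j=\E[X\,I_4(u_{jm}\otimes u_{jm})],\qquad 24\sum_j(2j+1)e_j^2\le\sigma^2 .
\end{equation}
Since $\N$ is invariant and independent of $\|f\|$, we have $\N^{[2]}=0$ and $e_0=O(1/\ell)$. It follows that $\Cov(\N,\zeta_{jm}^2)=12e_j+O(1/\ell)$.

\subsubsection{Existence of $\lambda_j$}

We must show that $6e_j/\ell$ converges. Put $u=u_{jm}$ and $u_{x,r}=P_{x,r}uP_{x,r}$. By \eqref{uop}, $\|u_{x,r}\|^2\lesssim_jr/\ell$. Since $\Psi_{r,x}$ is a function of $P_{x,r}f$,
\[
\E[X_rI_4(u\otimes u)]=\int\E[\Psi_{r,x}I_4(u_{x,r}^{\otimes2})]\,dx=O_j(\ell r^{-\gamma}).
\]
With \eqref{Psi}, this gives, for each fixed dyadic $s$,
\[
\frac{24e_j}\ell=\frac1{\ell^2}\int\E\Big[\sum_{r\le s}\Phi_{r,x}\;I_4\big((\sqrt\ell\,u_{x,s})^{\otimes2}\big)\Big]dx+O_j(s^{-\gamma}).
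\]
Use the basis of angular modes adapted to the frame $x$. The finitely many entries of $\sqrt{2\ell+1}\,u_{x,s}$ are then fixed linear combinations of Clebsch--Gordan coefficients $C^{\ell m_1}_{\ell m_2\,jm_3}$. These converge as $\ell\to\infty$ with the other indices fixed \cite[Chapter 8]{VMK}.

By the Mehler--Heine formula, $f$ in normal coordinates and its coefficients in this basis converge jointly in law to the planar random wave and its Fourier--Bessel coefficients. The limit has almost surely no singular zero, so $\sum_{r\le s}\Phi_{r,x}$ converges with them. Uniform integrability follows from Lemma \ref{local}(c). The main term above therefore converges for each $s$, and so does $e_j/\ell$.

\subsubsection{The limit laws}

By the multiplicity argument used earlier, the kernel of $X^{[2]}$ has operator norm $O(\sigma/\sqrt\ell)$. The same holds for the two outer flattenings of any invariant $4$-tensor of norm $O(\sigma)$. Only the middle flattening needs attention. By \eqref{ej}, $\sup_{j>J}|e_j|\le\sigma/\sqrt J$.

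If $v=\infty$, then $e_j=O_j(\ell)=o(\sigma)$ for each $j$. So $X^{[2]}+X^{[4]}$ is elementary, and Proposition \ref{crit} proves (i).

If $v<\infty$, then $\sigma\asymp\ell$, and $\sum_j(2j+1)\lambda_j^2<\infty$ by \eqref{ej}. Put
\[
R_J=3\sum_{2\le j\le J}e_j\sum_mI_4(u_{jm}\otimes u_{jm}).
\]
Three times the symmetrisation of $u\otimes u$ is a sum over three pairings. The middle flattening of one pairing is the projection onto $u$. Those of the other two have norm $\|u\|_{\rm op}^2$. Hence the middle flattening of the kernel of $X^{[4]}-R_J$ has norm at most $\sigma/\sqrt J+O_J(1)$.

For fixed $J$, both $\ell^{-2}\E[XR_J]$ and $\ell^{-2}\E R_J^2$ tend to $2\sum_{j\le J}(2j+1)\lambda_j^2$. Let $J=J(\ell)\to\infty$ slowly enough. Then $X^{[4]}-R_J$ is elementary and $\ell^{-2}\|X-R_J\|_2^2\to\tau^2$. Proposition \ref{low} gives $\tau^2>0$.

For finitely many real $a_{jm}$, take $U=X-R_J+\ell\sum a_{jm}\zeta_{jm}$. The bound on $U^\varphi$ required in Proposition \ref{crit} follows from \eqref{share} for $X-R_J$. For the other terms it follows from \eqref{uop}, since $\|\zeta_{jm}^\varphi\|_2^2\le\|u_{jm}\|_{\rm op}^2\operatorname{tr}T_\varphi$. Also $X-R_J$ is invariant, hence orthogonal to the $\zeta_{jm}$. By the Cram\'er--Wold device,
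\[
\big((X-R_J)/\ell,\ (\zeta_{jm})\big)\longrightarrow\big(\tau Z,\ (Z_{jm})\big)\quad\text{in law}.
\]
Finally, by \eqref{uop}, the squared $L^2$ distance from $R_J/\ell$ to $\sum_{j\le J_0}\lambda_j\sum_m(\zeta_{jm}^2-1)$ tends to $2\sum_{j>J_0}(2j+1)\lambda_j^2$. Letting $J_0\to\infty$ proves (ii).\qed

\section{Non-degeneracy of the Gaussian component}\label{S5}

We prove Proposition \ref{low}. From Sections \ref{S3} and \ref{S4} we use only Lemma \ref{kernel} and the standard partition.

Let $t>0$ be a small constant, and let $\ell$ be large in terms of $t$. Put $L=\lceil t^{-1/1000}\rceil$ and $R=t^{-8/\gamma}$, and choose a dyadic $\rho\asymp R^{1-\eps}$. A quantity is \emph{negligible} if it is $O_k(t^k)$ for all $k$. Write
\[
f=f_0+tg,
\]
where $g$ and $f_0/\sqrt{1-t^2}$ are independent copies of $f$.

\subsection{Low-lying saddles and the test variable}

Values and first derivatives at finitely many points are linearly independent on the solutions of $\Delta h+h=0$ in the plane. Indeed, by Rellich's lemma, a finitely supported distribution that annihilates all solutions has the form $(\Delta+1)u$ with $u$ finitely supported. It is therefore zero or of order at least two.

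Add to $\sin(x_1/\sqrt2)\sin(x_2/\sqrt2)$ a small solution that vanishes with its gradient at $0$ and is negative at the other saddles in $B(0,21)$. The resulting solution $F$ has exactly one singular zero in the closed ball $B(0,20)$. It is a non-degenerate saddle at $0$, where a figure-eight nodal curve joins two bounded positive domains.

Choose $\asymp\ell^2/R^2$ disjoint balls $B$ of radius $R$. A point $v\in\frac12B$ is a \emph{site} if:
\begin{itemize}
\item $\nabla f_0(v)=0$ and $|f_0(v)|\le t$;
\item in some normal coordinates at $v$, $f_0$ is within a small absolute constant of $F$ in $C^2(B(0,20))$;
\item $f_0$ has no $L^2t$-unstable point in $B(v,t^{-1/4})\setminus B(v,1)$.
\end{itemize}
The set $V_B$ of sites is $t^{-1/4}$-separated, and
\begin{equation}\label{sites}
\E|V_B|\gtrsim tR^2 .
\end{equation}
This follows from the Kac--Rice formula. Every local limit of $f$ is a stationary field whose spectrum contains the unit circle. So, given $\nabla f_0(v)=0$ and a value $f_0(v)\in[-t,t]$, the second condition has probability bounded below. Under the same conditioning, $(f_0,\nabla f_0)(z)$ is uniformly non-degenerate for $1\le d(v,z)\le t^{-1/4}$, by the linear independence above and the decay of correlations. The proof of Lemma \ref{local}(b) then shows that the third condition fails with probability $O(t^{1/2}L^2\log(1/t))$.

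Fix $Q_0\ge40/\eps$ and let $s_v=-\sin(Lf(v)/t)$. Given $f_0$, this is a function of $g(v)$. Let $\Theta_v$ be obtained by removing its Hermite components of order below $Q_0$. Their coefficients are $O(L^{Q_0}e^{-L^2/2})$, which is negligible. Put
\[
G_B=\sum_{v\in V_B}\Theta_v,\qquad G=\sum_BG_B .
\]
By \eqref{K}, a sum of $n$ of the $\Theta_v$ has conditional second moment $O(n)$ given $f_0$. In particular $\|G\|_2\lesssim\ell$. Also $G$ is orthogonal to all polynomials in $f$ of degree at most five. It therefore suffices to prove
\begin{equation}\label{goal}
\E[XG]\gtrsim\ell^2t/L .
\end{equation}

\subsection{Reduction to one ball}

Given $f_0$, the variable $\Psi_{r,x}$ is a function of $P_{x,r}g$. By Lemma \ref{modes},
\[
|\E[\Psi_{r,x}\Theta_v|f_0]|\le\|P_{x,r}\kappa_v\|^{Q_0}\,\E[\Psi_{r,x}^2|f_0]^{1/2}\lesssim\Big(\frac r{D(x,v)}\Big)^{Q_0/4}\E[\Psi_{r,x}^2|f_0]^{1/2}.
\]
For $r>\rho$, use this for the sites with $D(x,v)\ge r^{1+\eps}$, and Cauchy--Schwarz for the sum over the other sites. This gives $|\E[\Psi_{r,x}G]|\lesssim r^{\eps-\gamma}$, so these scales contribute $O(t^2\ell^2)$ to $\E[XG]$. For $r\le\rho$, the displayed bound shows that the pairs with $v\in V_B$ and $x\notin\pm2B$ also contribute $O(t^2\ell^2)$.

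Consider the antipodal ball $-2B$. If $\eta\to\infty$, then $K(z,v)$ tends to zero for $z$ at bounded distance from $-v$, being an alternating sum of slowly varying terms. Gaussian integration by parts and Proposition \ref{dec} show that this ball contributes $o(1)$ for each $B$. If $\eta=1$, then $\Phi_{r,-x}=\Phi_{r,x}$, and it doubles the main term. Using \eqref{Psi}, we get
\[
\E[XG]=\varpi\sum_B\E[\mathcal A_BG_B]+O(t^2\ell^2),\qquad\mathcal A_B=\int_{2B}\sum_{r\le\rho}\Phi_{r,x}\,dx=\sum_\Omega a(\Omega),
\]
where $\varpi\in\{1,2\}$. The weight $a(\Omega)\in[0,1]$ is Lipschitz for the Hausdorff distance. It equals $1$ if $\Omega$ meets $\frac32B$ and $\diam\Omega\le\rho$. It vanishes unless $\Omega\subset3B$ and $\diam\Omega\le2\rho$.

It remains to show that $\E[\mathcal A_BG_B]\gtrsim R^2t/L$.

\subsection{Functionals determined by few queries}

Cover $4B$ by closed unit balls $B_w$ with bounded overlap, called \emph{cells}, and take a subordinate partition of unity $\phi_w$ with bounded gradients. Let $\pi_w$ be the $L^2(B_w)$ projection onto the polynomials of degree at most $L$ in normal coordinates. A \emph{query} of $w$ reveals
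\[
\hat g_w=\pi_wg+t^b\xi_w ,
\]
where the $\xi_w$ are independent standard Gaussian vectors in these polynomial spaces and $b$ is a large constant.

\begin{lemma}\label{query}
Fix $f_0$. Let $\psi$, with $|\psi|\le1$, be the output of a procedure making at most $k$ adaptive queries.
\begin{itemize}
\item[(a)] $|\E[\psi G_B|f_0]|\lesssim L\sqrt k+L^2t^{1/4}k$.
\item[(b)] For a site $v$, $\E[\psi\Theta_v|f_0]$ is negligible in each of two cases. In the first, $k\le t^{-1/20}$ and all queried cells are at distance at least $t^{-1/4}/2$ from $v$. In the second, all queried cells lie in a ball of radius $4\rho$ at distance at least $R/3$ from $v$.
\end{itemize}
\end{lemma}

\begin{proof}
All expectations are conditional on $f_0$, and we may replace $\Theta_v$ by $s_v$. Given the observations $\mathcal O$, the vector $g$ is Gaussian with covariance
\[
\Sigma=(I+\Lambda)^{-1},\qquad\Lambda=t^{-2b}\sum_{w\ \rm queried}\pi_w^*\pi_w .
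\]
The operator $I-\Sigma$ lies between $0$ and $I$ and has rank $O(L^2k)$. Let $V_*$ be the set of sites with $\langle\kappa_v,(I-\Sigma)\kappa_v\rangle>1/100$.

If $v\notin V_*$, then $|\E[s_v|\mathcal O]|\le e^{-L^2/4}$. For any other site $v'$ we also have
\[
\langle\kappa_v,\Sigma(\kappa_v\pm\kappa_{v'})\rangle\ge0.99-|K(v,v')|-0.1\ge1/2 .
\]
So $g(v)\pm g(v')$ has conditional variance at least $1/4$, and $\E[s_vs_{v'}|\mathcal O]$ is negligible. Without any observation, $\E[s_vs_{v'}]$ is negligible for all $v\ne v'$. Subtracting, $\E[s_vs_{v'}1_{\{v,v'\in V_*\}}]$ is negligible as well. Hence
\begin{equation}\label{rev}
\|\E[G_B|\mathcal O]\|_2^2\le\E|V_*|+\text{negligible}.
\end{equation}
By Cauchy--Schwarz for the trace, \eqref{K} and the separation of the sites,
\[
|V_*|^2\lesssim\Big(\operatorname{tr}\Big[(I-\Sigma)\sum_{v\in V_*}\kappa_v\kappa_v^*\Big]\Big)^2\lesssim L^2k\sum_{v,v'\in V_*}K(v,v')^2\lesssim L^2k\,|V_*|\big(1+t^{1/4}|V_*|^{1/2}\big).
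\]
Thus $|V_*|\lesssim L^2k+t^{1/2}L^4k^2$, and \eqref{rev} proves (a).

For (b), let $\theta=t^{1/16}$ in the first case and $\theta=\rho/R$ in the second. As $z$ ranges over the queried cells, the poles $n(v,z)$ lie in $O(k)$ caps of radius $\theta$ in the first case, and in $O(1)$ such caps in the second. Let $\varphi$ be the sum of those members of the standard partition at scale $\theta$ whose supports are at distance at least $\theta$ from these caps.

Put $h=T_\varphi\kappa_v$. By Lemma \ref{kernel}, $h(v)\to1$ as $t\to0$, and $h$ is negligible on the queried cells. Since $\|h\|\le1$,
\[
\langle\kappa_v,\Sigma\kappa_v\rangle\ge\frac{h(v)^2}{\langle h,(I+\Lambda)h\rangle}\ge0.99 .
\]
So $v\notin V_*$, which proves (b).
\end{proof}

\subsection{Exploration of the nodal domains}

Consider the event $\mathcal G$ on which the following hold in $5B$:
\begin{itemize}
\item $\|g\|_{C^2}\le L$, and $\|\hat g_w-g\|_{C^1(B_w)}\le t^{b-1}$ for all $w$;
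\item $f$ has no $t^{b/2}$-unstable point, and $\nu(w)\le L$ for all $w$;
\item $O(R^{1-\gamma/2})$ nodal domains have diameter at least $\rho/2$.
\end{itemize}
By Lemma \ref{local}, Markov's polynomial inequality and Proposition \ref{long}, $\PP(\mathcal G^c)\le t^{b/3}$. All the variables below have moments bounded by powers of $R$ that do not depend on $b$. For large $b$, the event $\mathcal G^c$ therefore contributes $O(1)$ to $\E[\mathcal A_BG_B]$ and to each of the sums below.

Let $\beta_v$ be a fixed non-negative bump, supported in $B(v,2)$ and equal to $1$ on $B(v,1)$. Let $W$ be the set of cells that are not contained in $B$, or that contain an $L^2t$-unstable point of $f_0$ outside $\bigcup_vB(v,1)$. These cells are at distance at least $t^{-1/4}/2$ from the sites. Define
\[
f^+=f+\sqrt t\sum_v\beta_v,\qquad f_1=f_0+\sqrt t\sum_v\beta_v,\qquad\tilde f=f_1+t\sum_{w\in W}\phi_w\hat g_w .
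\]

On $\mathcal G$, the function $f$ has a unique saddle near each site $v$, with critical value $c_v=f(v)+O(L^2t^2)$. Passing from $f$ to $f^+$ merges two small positive domains at each site with $c_v<0$. It makes no other topological change.

On $\mathcal G$, the linear homotopy from $f^+$ to $\tilde f$ has no singular zero. Indeed, in a cell outside $W$, both functions are within $O(Lt)$ of $f_1$ in $C^1$, and $f_1$ has no $L^2t$-unstable point. At all other points $f^+=f$ and $\tilde f-f=O(t^b)$ in $C^1$. The resulting isotopy moves points by at most $1$, and by at most $t^{b/3}$ outside $\frac54B$. Hence, on $\mathcal G$,
\begin{equation}\label{split}
\mathcal A_B=\sum_{v\in V_B}1_{\{c_v<0\}}+\sum_{\tilde\Omega}a(\tilde\Omega)+O(R^{1-\gamma/2}),
\end{equation}
where $\tilde\Omega$ runs over the nodal domains of $\tilde f$. The error term contributes $O(R^{2-\gamma/2})=O(t^4R^2)$ to $\E[\mathcal A_BG_B]$.

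\emph{The first sum.} On $\mathcal G$ the sign of $c_v$ is determined by $O(1)$ queries near $v$. By Lemma \ref{query}(b), only the term $\Theta_v$ of $G_B$ correlates with it appreciably. Given $f_0$, let $\varrho$ be the density of $f(v)/t$. It is Gaussian, with variance one and mean in $[-1,1]$. Integration by parts gives
\[
\E[1_{\{f(v)<0\}}s_v|f_0]=-\int_{-\infty}^0\sin(Ly)\varrho(y)\,dy=\frac{\varrho(0)}L+O(L^{-2}).
\]
Replacing $f(v)$ by $c_v$ in the indicator costs $O(L^2t)$. By \eqref{sites}, the first sum contributes at least $cR^2t/L$.

\emph{The second sum.} The domains that meet no cell of $W$ are exactly the domains of $f_1$ with that property. Their total weight is a function of $f_0$. We may truncate it at $R^3$ without changing it on $\mathcal G$, and it is uncorrelated with $G_B$.

A \emph{root} is a pair $(w,C)$, where $w\in W$ and $C$ is a component of $\{\tilde f\ne0\}\cap B(w,5)$ meeting $B_w$. On $\mathcal G$, the isotopy shows that each $w$ has at most $\nu(w)\le L$ roots. Let $m(\tilde\Omega)$ be the number of roots contained in $\tilde\Omega$. The remaining domains have total weight $\sum_{w,i,m}\psi_{w,i,m}$, where $i\le L$, $m\le R^3$ is dyadic, and
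\[
\psi_{w,i,m}=\frac{a(\tilde\Omega)}{m(\tilde\Omega)}\,1_{\{m\le m(\tilde\Omega)<2m\}}
\]
for the domain $\tilde\Omega$ containing the $i$th root at $w$. We set $\psi_{w,i,m}=0$ if there is no such root.

The variable $\psi_{w,i,m}\le1/m$ is determined by $O(m)$ queries within distance $3\rho$ of $w$, as follows. To \emph{visit} a cell $w'$ is to query all cells of $W$ that meet $B(w',5)$. First visit $w$. The function $\tilde f$ is known outside the unvisited cells of $W$. Whenever the known part of $\tilde\Omega$ reaches such a cell, visit it. Each visit finds a new root in $\tilde\Omega$. So we may stop and return $0$ after $2m$ visits, or once the diameter exceeds $2\rho$.

By Lemma \ref{query}(b), $\E[\psi_{w,i,m}G_B|f_0]$ is negligible if $B_w\not\subset B$ or $m\le ct^{-1/20}$. Otherwise it is $O(Lt^{1/40})$, by Lemma \ref{query}(a). By Lemma \ref{local}(b), the expected number of cells of $W$ inside $B$ is $O(R^2L^2t\log(1/t))$. The second sum in \eqref{split} thus contributes
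\[
O\big(R^2t\cdot L^4t^{1/40}\log^2(1/t)\big),
\]
which is $o(R^2t/L)$ as $t\to0$. This proves \eqref{goal} for small fixed $t$, and with it Proposition \ref{low}.\qed

\appendix

\section{Local estimates}\label{AppA}

\begin{proof}[Proof of Lemma \ref{local}]
(a) Along a geodesic, $f$ is a stationary process of variance one with frequencies in $[-2,2]$. So the homogeneous term of degree $k$ in its Taylor series has $L^2(\PP)$ norm at most $(2|u|)^k/k!$ at the point $u$. On a circle this term is a trigonometric polynomial of degree $k$, so its supremum is at most $\sqrt{2k+1}$ times its quadratic mean. Each derivative costs a further factor $O(k)$. Summing over $k$ gives the bounds on the means. The Gaussian tails follow from Gaussian concentration.

(b) Let $M=C\sqrt{\log(1/\delta)}$. Outside an event of probability $O(\delta)$, the $C^2$ norm is at most $M$. A $\delta$-unstable point then produces a disc of radius $c\delta/M$ consisting of $3\delta$-unstable points. The expected area of such points is $O(\delta^3)$, since $(f,\nabla f)$ has a bounded density. Markov's inequality gives the bound $O(\delta M^2)$.

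(c) Let $\delta=e^{-d/2}$. With probability $1-O(e^{-d/3})$, there is no $\delta$-unstable point in $B(x,4)$, and $|f-P|<\delta/4$ there for a polynomial $P$ of degree $d$. From any point of $B(x,2)$ with $f\neq0$, the gradient line of $|f|$ reaches $\{|f|\ge\delta/2\}$ within length $1$. So each component counted by $\nu(x)$ contains a component of $\{|P|>\delta/4\}\cap B(x,4)$. By the Milnor--Thom bound there are $O(d^2)$ of these.

(d) Let $\|h\|=1$, and suppose $|h|\ge\delta$ at $m$ points $z_i$ that are $1$-separated. For suitable signs, \eqref{K} gives
\[
(m\delta)^2\le\Big\|\sum_i\pm\kappa_{z_i}\Big\|^2\lesssim m^{7/4},
\]
so $m\lesssim\delta^{-8}$. Since $|\nabla^2h|\lesssim1$, a point with $|\nabla h|\ge\delta/2$ is within distance $1$ of a point with $|h|\gtrsim\delta^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{modes}]
Let $R_\alpha$ be the rotation about $x$, and let $D=D(x,z)$. Let $p_m$ be the squared norm of the $m$th angular mode of $\kappa_z$. Then
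\[
\sum_mp_me^{im\alpha}=K(z,R_\alpha z)=\sum_jc_jP_j\big(1-2(D/\ell)^2\sin^2(\alpha/2)\big).
\]
Take $\alpha=i$ and use $P_j(\cosh s)\le e^{js}$. This gives $\sum_mp_m\cosh m\le e^{3D}$, and the first bound follows.

For real $\alpha$ we have $D(z,R_\alpha z)\ge D|\sin\alpha|$. So $|K(z,R_\alpha z)|\lesssim(D|\sin\alpha|)^{-1/2}$. Integrating against the Fej\'er kernel of order $62r$ gives the second bound.
\end{proof}

\section{Estimates on the kernels $K_\varphi$}\label{AppB}

\begin{proof}[Proof of Lemma \ref{kernel}]
Choose an orthonormal basis $\hat x,e,e'$ with $\hat y=\hat x\cos d+e\sin d$, so that $n(x,y)=\pm e'$. Write
\[
n=t\hat x+\sqrt{1-t^2}\,(e\cos\alpha+e'\sin\alpha),\qquad dn=\frac{dt\,d\alpha}{4\pi}.
\]
Up to a common phase and conjugation, the beam of degree $j$ with pole $n$ takes the value $(1-t^2)^{j/2}$ at $x$ and the value $w^j$ at $y$, where
\[
w=\sqrt{1-t^2}\cos d-t\sin d\cos\alpha+i\sin d\sin\alpha,\qquad|w|\le1 .
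\]
Therefore
\begin{equation}\label{Kphi}
K_\varphi(x,y)=\sum_jc_ja_j\operatorname{Re}\int\varphi(n)(1-t^2)^{j/2}w^j\,dn,\qquad a_j=\Big(\int_0^1(1-t^2)^jdt\Big)^{-1}\asymp\sqrt j .
\end{equation}

(a) We have $\partial_\alpha w=u\sin d$, where $u=t\sin\alpha+i\cos\alpha$. Moreover
\[
|u|^2=1-(n\cdot e')^2=|n\times n(x,y)|^2 .
\]
So $|u|\ge\beta$ on the support of $\varphi$, and all derivatives of $u$ are bounded. Integrate by parts $k$ times in $\alpha$, using $w^j=\partial_\alpha(w^{j+1})/((j+1)u\sin d)$. Each step gains a factor $O((\theta\beta j\sin d)^{-1})$. Since $a_j\int(1-t^2)^{j/2}dt\lesssim1$, this proves (a).

(b) The trace of $T_\varphi$ on $H_j$ is $O(\ell\theta^2)$, which gives the first bound. For $|t|\le1/2$, the cap meets the circle of latitude $t$ in a set of angles of measure $O(\theta)$. The range $|t|>1/2$ contributes $O(\theta^2)$ to \eqref{Kphi} when $y=x$. Hence $K_\varphi(x,x)\lesssim\theta$. The exponential bound follows from \eqref{Kphi}, because $|t|\ge|\hat x\cdot n_*|-2\theta$ on the cap.

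Finally, by the formula for highest-weight matrix coefficients \cite[Chapter 4]{VMK}, the diagonal entry of $T_\varphi$ at the $m$th angular mode of $H_j$ is
\[
(2j+1)\int\varphi(n)\binom{2j}{j+m}\Big(\frac{1+t}2\Big)^{j+m}\Big(\frac{1-t}2\Big)^{j-m}dn .
\]
The weight has total mass one. For $|m|\le j/4$ it is exponentially small when $|t|>1/2$. As before, the entry is $O(\theta)$. So the trace of $P_{x,r}T_\varphi P_{x,r}$ on each $H_j$ is $O(r\theta)$.
\end{proof}

\end{document}
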